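\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proof}{\noindent{\bf Proof:}}{\hfill$\square$\medskip}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\tM}{\widetilde{M}}

\begin{document}

\title{Continuity of Lyapunov Spectra of Geodesic Flows without Domination}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a closed Riemannian manifold with sectional curvatures in
$[-b^2,-a^2]$. We prove that if $b<3a/2$ then all Lyapunov exponents of the
Liouville measure are continuous under Gromov--Hausdorff convergence of such
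manifolds, although the curvature tensors need not converge. The Liouville
entropy is continuous for any $0<a\leq b$. As a consequence, the dichotomy of
Ma\~n\'e, Bochi and Viana is false for geodesic flows in every dimension
$n\geq3$. There are open sets of $C^2$ metrics in which the generic metric is
ergodic and has simple Lyapunov spectrum, while its Oseledets decomposition is
not dominated and hence differs from the finest Morse decomposition.
\end{abstract}

\noindent\textit{AMS 2020 subject classification:} Primary: 37H15, 37D40.
Secondary: 37D30, 37B35, 53C23.

\noindent\textit{Key words and phrases:} Lyapunov exponents, Morse
decomposition, Dominated splitting, Geodesic flows, Gromov--Hausdorff
convergence, Velocity averaging.

\section{Introduction}

Our aim is to prove that the Lyapunov spectrum of the geodesic flow of a pinched
negatively curved manifold varies continuously with the manifold, in a very weak
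topology, even where its Oseledets and Morse decompositions are different.

A continuous linear flow over a compact base, with an ergodic measure of full
support, has two natural decompositions. The Oseledets decomposition is
measurable. The finest Morse decomposition of the projective bundle is
continuous, and amounts to the finest dominated splitting. Alves--San Martin
\cite{AS} study when they agree, for any reductive structure group, and prove
that in this case the Lyapunov spectrum is continuous under $C^0$ perturbations
of the cocycle.

For continuous $\mathrm{Gl}(d,\mathbb{R})$-cocycles this is the only source of
continuity. By Bochi--Viana \cite{BV}, at a continuity point the Oseledets
splitting is trivial or dominated, and hence this holds generically. The same
dichotomy, which goes back to Ma\~n\'e \cite{Ma}, holds along almost every orbit
for $C^1$-generic volume preserving and symplectic diffeomorphisms
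\cite{B1,BV,B2}, and for $C^2$-generic Hamiltonians with two degrees of freedom
\cite{BD}. For geodesic flows the corresponding topology is the $C^2$ topology
of metrics. The proofs just quoted do not apply to it, because they use
perturbations localized in phase space, which a change of the metric cannot
produce.

We show that geodesic flows in fact behave in the opposite way. Consider the
closed smooth $n$-manifolds with sectional curvatures in $[-b^2,-a^2]$, and let
$\lambda_1\geq\cdots\geq\lambda_{n-1}$ be the positive exponents of the Liouville
measure. Our main result, Theorem \ref{main}, says that
\begin{quote}
\emph{if $b<3a/2$, that is, under strict $4/9$-pinching, every $\lambda_k$ is a
continuous function of the manifold in the Gromov--Hausdorff topology.}
\end{quote}
In particular the exponents are continuous under uniform convergence of such
metrics. No derivative of the curvature is assumed to be bounded, and the
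derivative cocycles need not converge uniformly. No irreducibility or genericity
is assumed of the limit.

From this we get in Theorem \ref{generic} that a generic strictly $4/9$-pinched
metric of class $C^2$ has simple spectrum. If $n\geq3$ is odd its Oseledets
splitting is not dominated, and the same is true near the hyperbolic metrics if
$n\geq4$ is even. Thus the dichotomy fails for geodesic flows in all dimensions
$n\geq3$.

Continuity without domination is known for random products of matrices, by
Furstenberg--Kifer \cite{FK} under irreducibility and by Avila--Eskin--Viana
\cite{AEV} in general. Backes--Brown--Butler \cite{BBB} prove it for
two-dimensional cocycles over hyperbolic systems whose holonomies converge
uniformly, which is ensured by H\"older convergence and fiber bunching. The
dependence of the Liouville entropy on the flow was studied in stronger
topologies, see Contreras \cite{Co}. Under strict $1/4$-pinching, Butler
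\cite{Bu} proves that $\lambda_1=\lambda_{n-1}$ forces constant curvature, and
Mitsutani \cite{Mi} proves simplicity of the spectrum on an open and dense set
of metrics of class $C^3$ or better. These last two results give no locally
uniform bound for the gaps in the $C^2$ topology, so they do not decide what
happens for generic $C^2$ metrics. We use them only in Section \ref{secgeneric}.

The paper is organized as follows. Section \ref{secprelim} fixes notation and
recalls the holonomies of the unstable cocycle.

Sections \ref{secaver} and \ref{secreg} contain the reason why geodesic flows are
special. The curvature lives on $M$ and not on the phase space, so its
oscillations cancel along most geodesics. This is the velocity averaging
phenomenon of Golse--Lions--Perthame--Sentis \cite{GLPS}, known in integral
geometry as smoothing by the X-ray transform (see \cite{KMS} for rough metrics).
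We prove a version whose constants involve no derivative of the curvature. It
gives the cocycle almost half a derivative in $L^2$, which is enough to control
the holonomies in measure.

In Section \ref{seccond} convergence of the entropies is turned into convergence
of the conditional measures on unstable leaves. Entropy is used to control
exponents, by other methods, in \cite{BCS,BLT}.

Section \ref{secquad} estimates the holonomy around thin quadrilaterals. This
prepares Section \ref{sectech}, where we prove the transversality statement that
replaces the irreducibility hypothesis of \cite{FK} and the twisting hypothesis
of Bonatti--Viana \cite{BoV}. It holds for every metric because the ideal
boundary is a horosphere together with a single point. That fact was used to
exclude invariant foliations by Foulon \cite{Fo}.

The continuity theorem is proved in Section \ref{seccont}, and Section
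\ref{secgeneric} compares the two decompositions.

We remark that the inequality $2b<3a$ is needed twice, for independent reasons,
in Corollary \ref{corhol} and in Lemma \ref{lemsinv}. We do not know whether it
is optimal.

\section{Geodesic flows and holonomies}\label{secprelim}

Let $M$ be a closed connected manifold of dimension $n\geq2$ and put $m=n-1$.
For $0<a\leq b$ we write $\cR(a,b)$ for the set of smooth metrics on $M$ with
sectional curvatures in $[-b^2,-a^2]$. Fix $g\in\cR(a,b)$, with curvature tensor
$R$. Its geodesic flow on the unit tangent bundle $SM$ is denoted by $\phi_t$,
and $f=\phi_1$. The flow is Anosov, and mixing for the Liouville probability
$\mu$. The geodesic defined by $v$ is $\gamma_v$, parallel transport along it is
$P_t(v)$, and $N_v=v^\perp$. Distances in $SM$ refer to the Sasaki metric.

A smooth field $Q$ of algebraic curvature tensors is called \emph{admissible} if
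its sectional curvatures lie in $[-b^2,-a^2]$. Put $Q_v=Q(\cdot,v)v$. The Riccati
equation along $\gamma_v$,
\[
U'+U^2+Q_{\phi_tv}=0,
\]
has exactly one symmetric solution on the normal bundle with $a\leq U\leq b$ for
all $t\in\mathbb{R}$. Its value at $t=0$ is written $U_Q(v)$. The solution equal
to $aI$ at time $-T$ also stays between $a$ and $b$, and at $t=0$ it differs from
$U_Q(v)$ by at most $be^{-2aT}$.

Put $U=U_R$ and define $A_t(v):N_v\to N_{\phi_tv}$ by $A'=UA$, $A_0=I$. Then
\begin{equation}\label{rates}
e^{at}|X|\leq|A_t(v)X|\leq e^{bt}|X|,\qquad t\geq0 .
\end{equation}
The bundles $E^u$ and $E^s$ are the graphs of $U(v)$ and $-U(-v)$. The projection
to $M$ identifies $E^u(v)$ with $N_v$ and $d\phi_t$ with $A_t$. Hence the positive
exponents $\lambda_1\geq\cdots\geq\lambda_m$ of $\mu$ are those of $A$, and
\begin{equation}\label{Lk}
L_k=\lambda_1+\cdots+\lambda_k=\inf_{T\geq1}\frac1T\int\log\|\Lambda^kA_T\|\,d\mu ,
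\end{equation}
the infimum being also the limit. By Pesin's formula the entropy of $(f,\mu)$ is
$h(g)=L_m=\int\operatorname{tr}U\,d\mu$.

The strong unstable and stable leaves are $W^u(v)$ and $W^s(v)$. We give them the
metrics of the horospheres. In the universal cover $S\tM$ these are comparable to
the Sasaki metric at bounded distances, with constants depending only on $a$, $b$
and the bound \cite{HI}. Whenever the endpoints $v^\pm\in\partial\tM$ of
$\gamma_v$ appear, we are working in $S\tM$. The map $w\mapsto w^+$ is a
homeomorphism $W^u(v)\to\partial\tM\setminus\{v^-\}$.

We embed the Euclidean bundle $TM$ in a trivial bundle $M\times\mathbb{R}^D$, and
view $U(v)$ and $A_t(v)$ as $D\times D$ matrices vanishing on the orthogonal
complement of $N_v$. Thus $A_0(v)$ is the orthogonal projection onto $N_v$.

For the rest of this section assume $b<2a$. Then $U$ is of class $C^1$
(\cite{HP}, or Lemma \ref{lemricc} below), and so are the invariant foliations.
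By (\ref{rates}) the cocycle is fiber bunched, so it has holonomies (see
\cite{KS} and \cite{Bu}, Section 2). For $w\in W^u(v)$ they are the isomorphisms
$N_v\to N_w$ given by
\[
H^u_{vw}=\lim_{t\to+\infty}H^{u,t}_{vw},\qquad
H^{u,t}_{vw}=A_t(\phi_{-t}w)A_{-t}(v).
\]
For $w\in W^s(v)$, $H^s_{vw}$ is the limit of the same expression as
$t\to-\infty$. Putting $H^u_{v,\phi_tv}=H^s_{v,\phi_tv}=A_t(v)$ extends $H^u$ to
the pairs with $v^-=w^-$, and $H^s$ to the pairs with $v^+=w^+$. Each of the two
families is continuous, satisfies $H_{wz}H_{vw}=H_{vz}$, and differs from the
orthogonal projection $N_v\to N_w$ by $O(d(v,w))$ when $d(v,w)\leq1$.

The next two facts are known (see \cite{Sa,Bu}). We recall the proofs.

\begin{lemma}\label{lemchart}
\begin{enumerate}
\item Given $v,v'\in S\tM$, let $\pi_{vv'}$ send $w\in W^u(v)$ to the vector
$w'\in W^u(v')$ with $w'^+=w^+$. It is defined when $w^+\neq v'^-$, it is $C^1$,
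and $d\pi_{vv'}(w)=H^s_{ww'}$.
\item There is a $C^1$ diffeomorphism $\Phi_v:W^u(v)\to N_v$ with
$d\Phi_v(w)=H^u_{wv}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\pi_{vv'}$ is a holonomy of the weak stable foliation, which is tangent
to a $C^1$ distribution. So it is $C^1$, and between nearby points its
differential is the orthogonal projection up to an error of the order of their
distance. After flowing one of the leaves we can assume $w'\in W^s(w)$.
Conjugating by $\phi_t$ we get
$d\pi_{vv'}(w)=A_{-t}(\phi_tw')(I+O(e^{-at}))A_t(w)$, which tends to $H^s_{ww'}$
because $b<2a$.

For $w\in W^u(v)$ let $e_v(w)$ be the projection onto $N_v$ of the vector that
joins the base point of $v$ to that of $w$ in $\tM$. The maps
$w\mapsto A_t(\phi_{-t}v)\,e_{\phi_{-t}v}(\phi_{-t}w)$ vanish at $v$. By the same
estimate their differentials converge locally uniformly to $H^u_{wv}$. The limit
$\Phi_v$ satisfies $\Phi_v=A_t\circ\Phi_{\phi_{-t}v}\circ\phi_{-t}$. By
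compactness each $\Phi_v$ is injective on a ball of fixed radius, whose image
contains a ball of fixed radius. Letting $t\to\infty$ in the last identity we see
that $\Phi_v$ is bijective.
\end{proof}

\section{Averages along geodesics}\label{secaver}

In this and the next two sections we fix $g,g_j\in\cR(a,b)$ with
\[
\varepsilon_j=\|g_j-g\|_{C^1}\to0 .
\]
We take $j$ large, and all constants $C$, $c$ and $O(\cdot)$ are independent of
$j$.

Let $\iota_j$ be the positive $g$-symmetric automorphism of $TM$ such that
$g_j(\iota_j\cdot,\iota_j\cdot)=g$. It tends to the identity in the $C^1$
topology. We use $\iota_j$ to carry all objects defined by $g_j$ to $(TM,g)$, and
mark them with a superscript $j$. So $\phi^j_t$ and $\mu^j$ live on $SM$,
$\nabla^j$ is a connection compatible with $g$, and $R^j$ is admissible.

Since the Christoffel symbols converge, $\nabla^j-\nabla$ tends uniformly to
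zero. Hence the Sasaki metrics converge uniformly, and so do $\phi_t^j$ and
$P^j_t$ for bounded $t$. The density $d\mu^j/d\mu$ tends uniformly to $1$. The
injectivity radius is half the length of the shortest noncontractible loop, so it
is bounded below. Finally, Jacobi fields satisfy
\begin{equation}\label{jacobi}
|J(t)|+|J'(t)|\leq Ce^{b|t|}\left(|J(0)|+|J'(0)|\right).
\end{equation}
As the curvature is bounded, it follows that $\phi^j_t(v)$ and $P^j_t(v)$ are
$C$-Lipschitz in $v$ for $|t|\leq1$.

\begin{definition}
Let $0<\delta\leq1/2$. A continuous tensor field $\Xi$ on $M$ is
\emph{$\delta$-oscillating} if $|\Xi|\leq1$ and
$\left|\int_M\langle\Xi,\psi\rangle\right|\leq\delta\|\psi\|_{W^{1,1}}$ for every
Lipschitz tensor field $\psi$ of the same type. The norms and the volume are
those of $g$.
\end{definition}

For a tensor field $\Xi$ put
\[
I_t\Xi(v)=\int_0^tP^j_\tau(v)^{-1}\,\Xi(\gamma^j_v(\tau))\,d\tau ,
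\]
and write $\omega(\delta)=(\delta\log(1/\delta))^{1/2}$.

\begin{lemma}\label{lemaver}
If $\Xi$ is $\delta$-oscillating then
$\|I_t\Xi\|_{L^2(\mu^j)}\leq C(1+|t|)\,\omega(\delta)$ for all $t\in\mathbb{R}$.
\end{lemma}

\begin{proof}
All geometric objects in this proof are those of $g_j$, and $I_t=I_t\Xi$. By
invariance of $\mu^j$ it is enough to bound
$S=\sup_{0\leq s\leq s_0}\|I_s\|_{L^2}$ for some $s_0>0$ independent of $j$. We
take $s_0$ smaller than the injectivity radius.

Let $\mathcal{J}(x,y)=\mathcal{J}(y,x)$ be the Jacobian of $\exp_x$ at
$\exp_x^{-1}y$. For $s\leq s_0$ consider
\[
B=\int_{SM}\int_0^s\!\!\int_0^s\langle\dot I_t,\dot I_{t'}\rangle\,
\mathcal{J}(\gamma_v(t),\gamma_v(t'))\,dt\,dt'\,d\mu^j(v).
\]
Without the weight $\mathcal{J}$ this would be $\|I_s\|_{L^2}^2$. The weight
cancels the Jacobian of polar coordinates, whose derivatives we do not control.
Indeed, by invariance of $\mu^j$, and with $r=d(x,y)$,
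\[
B=\frac{2}{\operatorname{vol}SM}\int_M\int_M(s-r)_+\,r^{1-n}
\langle P_{xy}\Xi(x),\Xi(y)\rangle\,dy\,dx ,
\]
where $P_{xy}$ is parallel transport along the segment from $x$ to $y$. Replacing
$r^{1-n}$ by $\max(r,\delta)^{1-n}$ changes the inner integral by $O(\delta)$.
For fixed $x$ the field $y\mapsto P_{xy}\Xi(x)$ has bounded derivative, because
the curvature is bounded. Hence
\[
\psi(y)=(s-r)_+\max(r,\delta)^{1-n}\,
\frac{d\operatorname{vol}_{g_j}}{d\operatorname{vol}_g}(y)\,P_{xy}\Xi(x)
\]
has $\|\psi\|_{W^{1,1}}\leq C\log(1/\delta)$. Therefore $|B|\leq C\omega(\delta)^2$.

It remains to remove the weight. Along a geodesic let $Y(t,t')$ be the normal
Jacobi tensor in the variable $t$ with $Y=0$ and $\partial_tY=I$ at $t=t'$,
written in a parallel frame. Then $-\partial_{t'}Y$ is the Jacobi tensor with
value $I$ and derivative $0$ at $t=t'$. Write $Y=(t-t')I+E$. The Jacobi equation
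gives
\[
|E|\leq C|t-t'|^3,\quad|\partial_tE|+|\partial_{t'}E|\leq C|t-t'|^2,\quad
|\partial_t\partial_{t'}E|\leq C|t-t'| .
\]
So the symmetric function
$q(t,t')=\mathcal{J}(\gamma(t),\gamma(t'))-1=\det\left(Y/(t-t')\right)-1$
vanishes on the diagonal, and satisfies $|\partial_tq|\leq Cs_0$ and
$|\partial_t\partial_{t'}q|\leq C$ on $[0,s]^2$. Integrating by parts in both
variables,
\[
\int_0^s\!\!\int_0^s\langle\dot I_t,\dot I_{t'}\rangle q\,dt\,dt'=
-2\int_0^s\langle I_s,I_t\rangle\,\partial_tq(t,s)\,dt+
\int_0^s\!\!\int_0^s\langle I_t,I_{t'}\rangle\,\partial_t\partial_{t'}q\,dt\,dt' .
\]
Thus $\left|B-\|I_s\|^2_{L^2}\right|\leq Cs_0^2S^2$, and
$S^2\leq C\omega(\delta)^2+Cs_0^2S^2$. We conclude by choosing $s_0$ with
$Cs_0^2\leq1/2$.
\end{proof}

\section{Convergence and regularity of the cocycles}\label{secreg}

For admissible $Q$ let $U^j_Q$ be the Riccati solution defined by $Q$, the flow
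$\phi^j$ and the connection $\nabla^j$. In particular $U^j=U^j_{R^j}$.

\begin{lemma}\label{lemricc}
If $Q$ and $\bar Q$ are admissible then
\[
|U^j_Q(v)-U^j_{\bar Q}(v)|\leq C\int_{-\infty}^0e^{2at}\,|I_t(Q-\bar Q)(v)|\,dt .
\]
If $b<2a$ then $U^j_Q$ is $C^1$ and
\[
|dU^j_Q(v)|\leq C+C\int_{-\infty}^0e^{(2a-b)t}\,|I_t(\nabla^jQ)(v)|\,dt .
\]
The constants do not depend on $Q$ and $\bar Q$.
\end{lemma}

\begin{proof}
We omit $j$ and use a parallel frame. The difference $Z=U_Q-U_{\bar Q}$ satisfies
$Z'+U_QZ+ZU_{\bar Q}=(\bar Q-Q)_{\phi_tv}$. Let $X'=XU_Q$ and $Y'=U_{\bar Q}Y$,
with $X(0)=Y(0)=I$. For $t\leq0$ these matrices and their derivatives are
$O(e^{at})$, and
\[
Z(0)=\int_{-\infty}^0X(t)\,(\bar Q-Q)_{\phi_tv}\,Y(t)\,dt .
\]
An integration by parts gives the first inequality.

Now vary $v$ with unit speed. Let $J$ be the resulting Jacobi field and $V$ the
covariant derivative of the Riccati solution in the direction of the variation.
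Since $U_Q$ is symmetric and kills the velocity, the components of $V$ that
involve the velocity are $O(|J'|)$. Differentiate the Riccati equation. Commuting
the covariant derivatives produces a term $O(|J|)$, and differentiating the
velocity in $Q_{\phi_tv}$ produces a term $O(|J'|)$. By (\ref{jacobi}) the normal
block of $V$ satisfies
\[
V'+U_QV+VU_Q=-(\nabla_JQ)_{\phi_tv}+O(e^{b|t|}),
\]
so that
\[
V(0)=-\int_{-\infty}^0X(t)\left((\nabla_JQ)_{\phi_tv}+O(e^{b|t|})\right)X(t)^*\,dt .
\]
To justify this, apply the computation to the solution equal to $aI$ at time
$-T$. It is smooth in $v$ and satisfies the corresponding formula on $[-T,0]$. As
$b<2a$, these integrals converge uniformly when $T\to\infty$. Finally, the
coefficients of $\nabla Q$ in the integral, and their time derivatives, are
$O(e^{(2a-b)t})$. Integrating by parts gives the second inequality.
\end{proof}

\begin{proposition}\label{propconv}
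We have $U^j\to U$ in $L^2(\mu)$, and $A^j_t\to A_t$ in measure for each
$t\in\mathbb{R}$. In particular $h(g_j)\to h(g)$.
\end{proposition}

\begin{proof}
In coordinates, the curvature tensor with lowered indices is a combination of
second derivatives of the metric with constant coefficients, plus terms involving
at most one derivative. Hence $R^j-R$ is locally a sum of functions
$O(\varepsilon_j)$ and first derivatives of such functions. It is also bounded.
So $c(R^j-R)$ is $\varepsilon_j$-oscillating for some $c>0$, and Lemmas
\ref{lemaver} and \ref{lemricc} give
$\|U^j-U^j_R\|_{L^2}\leq C\omega(\varepsilon_j)$. On the other hand $U^j_R\to U$
uniformly, because the solutions started at time $-T$ converge uniformly for each
$T$. This proves the first claim, and the claim on entropies.

By Gronwall's inequality and continuity of $U$, for fixed $t$ we have
\[
|A^j_t(v)-A_t(v)|\leq o(1)+C\left|\int_0^t|U^j-U|(\phi^j_\tau v)\,d\tau\right| ,
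\]
which tends to zero in $L^2$.
\end{proof}

\begin{proposition}\label{propreg}
Suppose $b<2a$ and let $0<s<1/2$. There are functions $G_j:SM\to[0,\infty]$ with
$\|G_j\|_{L^2}\leq C$ such that, for all $v,w\in SM$,
\[
|A^j_1(v)-A^j_1(w)|\leq d(v,w)^s\left(G_j(v)+G_j(w)\right).
\]
\end{proposition}

\begin{proof}
Mollify $R^j$ by means of the fixed metric $g$:
\[
Q^\delta(x)=\int\kappa_\delta(x,y)\,P^g_{yx}R^j(y)\,dy .
\]
Here $\kappa_\delta$ is a nonnegative bump function of $d(x,y)/\delta$,
normalized to have integral $1$ in $y$. Being a convex combination, $Q^\delta$ is
admissible, and $|\nabla^jQ^\delta|\leq C/\delta$. The adjoint mollifier moves a
field $\psi$ by at most $C\delta\|\psi\|_{W^{1,1}}$ in $L^1$, so
$c(R^j-Q^\delta)$ is $\delta$-oscillating. By integration by parts
$c\delta\nabla^jQ^\delta$ is $\delta$-oscillating as well.

Put $u_i=U^j_{Q^\delta}$ with $\delta=2^{-i}$, for $i$ larger than a fixed $i_0$.
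Lemmas \ref{lemaver} and \ref{lemricc} give
\[
\|U^j-u_i\|_{L^2}+2^{-i}\|du_i\|_{L^2}\leq C\sqrt i\,2^{-i/2}.
\]
Let $\mathsf{M}$ be the Hardy--Littlewood maximal operator of $SM$. It is bounded
in $L^2$, and any $C^1$ function satisfies
$|u(v)-u(w)|\leq Cd(v,w)(\mathsf{M}|du|(v)+\mathsf{M}|du|(w))$, see \cite{Ha}.
Hence
\[
G=1+\sum_{i>i_0}2^{is}\left(|U^j-u_i|+2^{-i}\,\mathsf{M}|du_i|\right)
\]
is bounded in $L^2$. Using $u_i$ with $2^{-i}$ comparable to $d(v,w)$ we get
$|U^j(v)-U^j(w)|\leq Cd(v,w)^s(G(v)+G(w))$.

The flow and the parallel transport are uniformly Lipschitz for $|t|\leq1$. So
\[
|A^j_1(v)-A^j_1(w)|\leq Cd(v,w)+C\int_0^1|U^j(\phi^j_tv)-U^j(\phi^j_tw)|\,dt ,
\]
and we can take $G_j=C\int_0^1G\circ\phi^j_t\,dt$.
\end{proof}

\begin{corollary}\label{corhol}
Suppose $2b<3a$. Let $\nu$ be a probability on $SM\times SM$ with both marginals
equal to $\mu^j$. Assume that $\nu$-almost every pair lies in a strong unstable
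leaf of $\phi^j$, at leaf distance at most $1$. Then the holonomies of $g_j$
satisfy
\[
\int|H^u_{vw}-H^{u,l}_{vw}|\,d\nu(v,w)\leq Ce^{-cl},\qquad l=0,1,2,\ldots,
\]
with $C,c>0$ independent of $j$ and $\nu$.
\end{corollary}

\begin{proof}
Choose $s<1/2$ with $c=as-(b-a)>0$. Put $v_l=\phi^j_{-l}v$ and
$w_l=\phi^j_{-l}w$. Then
\[
H^{u,l+1}_{vw}-H^{u,l}_{vw}=
A^j_l(w_l)\left(A^j_1(w_{l+1})-A^j_1(v_{l+1})\right)A^j_{-l-1}(v).
\]
Since $d(v_l,w_l)\leq Ce^{-al}$, the norm of this difference is at most
$Ce^{-cl}(G_j(v_{l+1})+G_j(w_{l+1}))$. Now integrate and sum over $l$.
\end{proof}

\section{Conditional measures on unstable leaves}\label{seccond}

Let $\cP$ be a finite partition of $SM$ into the simplices of a fine smooth
triangulation, with common faces assigned arbitrarily. For an interval
$I\subset\mathbb{Z}$ put $\cP_I=\bigvee_{i\in I}f^{-i}\cP$, and write
$\cP_-=\cP_{(-\infty,0]}$. Let $\mu_v$ be the conditional measure of $\mu$ on the
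atom $\cP_-(v)$. The partitions $\cP^j_I$ and the measures $\mu^j_v$ are defined
from the same $\cP$, using $\phi^j_1$ and $\mu^j$.

\begin{lemma}\label{lempart}
If $\cP$ is fine enough then, for almost every $v$, the atom $\cP_-(v)$ is
contained in the unit ball of $W^u(v)$ about $v$, and
$\cP_{\mathbb{Z}}(v)=\{v\}$. The same holds for all $g_j$ with $j$ large.
\end{lemma}

\begin{proof}
Take $v$ with dense backward $f$-orbit and $w\in\cP_-(v)$. Nearby lifts of $v$
and $w$ remain close for all negative times, so $w=\phi_\tau w_0$ with
$w_0\in W^u(v)$ close to $v$. The fineness needed here depends only on the
Lipschitz constant of the flow, the injectivity radius, $a$ and $b$.

Suppose $\tau\neq0$. Then $\phi_\tau$ is ergodic, so there is a closed ball $O$
such that $O$ and $\phi_\tau O$ lie in the interiors of different elements of
$\cP$. For infinitely many $i>0$ we have $f^{-i}v\in O$, while
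$d(f^{-i}w,\phi_\tau f^{-i}v)\to0$. This is a contradiction, so $\tau=0$. If
$w\in\cP_{\mathbb{Z}}(v)$ then also $w^+=v^+$, and hence $w=v$.
\end{proof}

The $r$-neighborhood of the boundary of $\cP$ has measure $O(r)$. By the
Borel--Cantelli lemma, almost every atom $\cP_-(v)$ therefore contains a
neighborhood of $v$ in $W^u(v)$. By absolute continuity of the unstable
foliation, $\mu_v$ is equivalent to the volume of $W^u(v)$ restricted to the
atom. The usual bounds for the densities involve derivatives of the curvature, so
they are not uniform in $j$. We use the entropy instead.

\begin{proposition}\label{propcond}
For every continuous $\psi:SM\to\mathbb{R}$ the functions
$v\mapsto\int\psi\,d\mu^j_v$ converge in $L^1(\mu)$ to
$v\mapsto\int\psi\,d\mu_v$.
\end{proposition}

\begin{proof}
By Lemma \ref{lempart}, $\cP$ is a generator. So $\psi$ can be approximated in
$L^1(\mu)$ by a function $\psi_T$ of the $f$-itinerary during $[-T,T]$. Let
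$\psi^j_T$ be the same function of the $\phi^j_1$-itinerary. The boundary of
$\cP$ is a null set, so $\psi_T^j\to\psi_T$ almost everywhere. Hence it is enough
to prove that $\mathbb{E}^j[\psi^j_T|\cP^j_-]\to\mathbb{E}[\psi_T|\cP_-]$ in
$L^1$.

Write $\Ent$ for conditional Shannon entropy. As $\cP$ generates,
$\Ent_{\mu^j}(\cP^j_{[1,T]}|\cP^j_-)=Th(g_j)$. For $l\geq T$ Pinsker's inequality
gives
\begin{multline*}
\left\|\mathbb{E}^j[\psi^j_T|\cP^j_-]-
\mathbb{E}^j[\psi^j_T|\cP^j_{[-l,0]}]\right\|^2_{L^1(\mu^j)}\\
\leq2\|\psi^j_T\|_\infty^2
\left(\Ent_{\mu^j}(\cP^j_{[1,T]}|\cP^j_{[-l,0]})-Th(g_j)\right).
\end{multline*}
By Proposition \ref{propconv} the last parenthesis tends, as $j\to\infty$, to
$\Ent_\mu(\cP_{[1,T]}|\cP_{[-l,0]})-Th(g)$. This tends to zero as $l\to\infty$.
For fixed $l$ we have
$\mathbb{E}^j[\psi^j_T|\cP^j_{[-l,0]}]\to\mathbb{E}[\psi_T|\cP_{[-l,0]}]$ almost
everywhere. The martingale theorem finishes the proof.
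\end{proof}

\section{Holonomy around thin quadrilaterals}\label{secquad}

This section and the next concern a single metric $g\in\cR(a,b)$ with $b<2a$, and
the constants may depend on all its derivatives.

A \emph{quadrilateral} is a quadruple $(v,w,v',w')$ in $S\tM$ with
$w\in W^u(v)$, $w'\in W^u(v')$, $v^+=v'^+$ and $w^+=w'^+$. Its holonomy is
\[
H^s_{v'v}H^u_{w'v'}H^s_{ww'}H^u_{vw}\in\mathrm{Gl}(N_v).
\]
From now on we write $v_t=\phi_tv$.

\begin{lemma}\label{lemquad}
Let $T\geq1$ be an integer. Suppose that a quadrilateral satisfies, for
$0\leq t\leq T$,
\[
d(v_t,v'_t)+d(w_t,w'_t)\leq c_0e^{-at},\qquad
d(v_t,w_t)+d(v'_t,w'_t)\leq c_0e^{-a(T-t)} .
\]
Then the holonomy of $(v_T,w_T,v'_T,w'_T)$ is $I+O(T^2e^{(b-2a)T})$, with a
constant depending only on $g$ and $c_0$.
\end{lemma}

\begin{proof}
Discarding a bounded number of steps at both ends of $[0,T]$ conjugates the
holonomy by a bounded map with bounded inverse. So we can assume that $c_0$ is
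small.

Let $\mathcal{Z}$ be the manifold of pairs $(u,S)$, with $u\in SM$ and $S$ a
positive symmetric operator on $N_u$, embedded in a Euclidean space. Solving the
Riccati equation for unit time defines a smooth map $\hat f$ of $\mathcal{Z}$.
The points $\hat u=(u,U(u))$ form a compact invariant $C^1$ submanifold. Along it
$T\mathcal{Z}$ is the invariant sum of the lifts of $E^u$, $E^s$ and the flow
direction, and of the vertical bundle, which is contracted. Put
\[
z_t=\hat w'_t-\hat w_t-\hat v'_t+\hat v_t,\qquad t=0,\ldots,T .
\]
The product of the lengths of two adjacent sides is $O(e^{-aT})$ at all times.
Hence, by bilinear interpolation between the four points, a smooth map $\Psi$
defined near the graph of $U$ satisfies
\begin{equation}\label{taylor}
\Psi(\hat w'_t)-\Psi(\hat w_t)-\Psi(\hat v'_t)+\Psi(\hat v_t)=
d\Psi(\hat v_t)z_t+O(e^{-aT}).
\end{equation}
Taking for $\Psi$ a retraction onto $\mathcal{Z}$ we see that $z_t$ is tangent to
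$\mathcal{Z}$ up to $O(e^{-aT})$. Taking an extension of $\hat f$ we get
$z_{t+1}=d\hat f\,z_t+O(e^{-aT})$. Both $z_0$ and $z_T$ are $O(e^{-aT})$. We
estimate the unstable component backward from $T$, and the other components
forward from $0$. This gives $z_t=O(Te^{-aT})$ for all $t$.

At each integer time choose a smooth orthonormal frame of $N$ near $v_t$, from a
fixed finite collection of local frames on $SM$. In these frames the matrix
$B(u)$ of $A_1(u)$ is a smooth function of $\hat u$. By (\ref{taylor}),
\[
B(w'_t)-B(w_t)-B(v'_t)+B(v_t)=O(Te^{-aT}).
\]
Write $H^u_{v_tw_t}=I+X_t$ and $H^u_{v'_tw'_t}=I+X'_t$, where $X_t$ and $X'_t$
are $O(e^{-a(T-t)})$. We have $(I+X_{t+1})B(v_t)=B(w_t)(I+X_t)$, and the same
with primes. The differences $B(v'_t)-B(v_t)$ and $B(w'_t)-B(w_t)$ are
$O(e^{-at})$. So subtracting the two identities gives
\[
X'_{t+1}-X_{t+1}=B(w_t)(X'_t-X_t)B(v_t)^{-1}+O(Te^{-aT}).
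\]
By (\ref{rates}) each step multiplies the norm by at most $e^{b-a}$. Hence
$X'_T-X_T=O(T^2e^{(b-2a)T})$. The two stable holonomies at time $T$ are
$I+O(e^{-aT})$, and the lemma follows.
\end{proof}

\section{Main technical lemma}\label{sectech}

Let $g\in\cR(a,b)$ with $2b<3a$, and fix $1\leq k<m$ with
$\lambda_k>\lambda_{k+1}$. The slow subspace
\[
F(w)=\Big\{X\in N_w:\limsup_{t\to+\infty}\frac1t\log|A_t(w)X|<\lambda_k\Big\}
\]
is invariant under $H^s$, and has codimension $k$ for almost every $w$.

\begin{lemma}\label{lemmain}
For $\mu$-almost every $v$ the following holds. For every $k$-plane
$W\subset N_v$ we have $H^u_{vw}W\cap F(w)=\{0\}$ for $\mu_v$-almost every $w$.
\end{lemma}

We divide the proof into steps. The first is to collect the slow subspaces into a
continuous bundle of $k$-forms.

By Lemma \ref{lemchart} the volumes of the unstable leaves define a single
measure class on $\partial\tM$. Let $\Omega\subset\partial\tM$ be the set of
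endpoints $w^+$ for which $F(w)$ has codimension $k$. It is
$\pi_1(M)$-invariant and has full measure. Given $v$ and
$\eta\in\Omega\setminus\{v^-\}$, take $w\in W^u(v)$ with $w^+=\eta$. Let
$\alpha(v,\eta)\in\Lambda^kN_v^*$ be the unit $k$-form with kernel
$H^u_{wv}F(w)$, which is defined up to sign. For fixed $\eta$ it is continuous in
$v$, because $F$ is $H^s$-invariant.

For $0<\rho\leq\infty$ let $\cA^\rho_v$ be the smallest subspace that contains
$\alpha(v,w^+)$ for almost every $w$ in the open $\rho$-ball of $W^u(v)$ about
$v$. Put $\cA=\cA^\infty$.

\begin{lemma}\label{lembundle}
$\cA$ is a nonzero continuous subbundle, invariant under $H^u$, and
$\cA=\cA^\rho$ for some finite $\rho$. If a subspace contains $\alpha(v,w^+)$ for
almost all $w$ in a nonempty open subset of $W^u(v)$ then it contains $\cA_v$.
\end{lemma}

\begin{proof}
There is a compact set $E$ of endpoints of the $\rho$-ball such that
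$\cA^\rho_v$ is the range of $\int_E\alpha(v,\eta)\otimes\alpha(v,\eta)\,d\eta$.
This operator is continuous in $v$, and at nearby points $v'$ its range is
contained in $\cA^\rho_{v'}$. So $\dim\cA^\rho$ is lower semicontinuous.

By definition $\cA$ is $H^u$-invariant. The subset of $SM$ where its dimension is
minimal is therefore a closed union of weak unstable leaves. These leaves are
dense, so the dimension is constant. The operators above then show that $\cA$ is
continuous. The open sets $\{\cA^\rho=\cA\}$ increase with $\rho$ and cover $SM$,
so one of them is $SM$. For the last claim, apply the flow until the open set
contains a $\rho$-ball.
\end{proof}

We remove from $\Omega$ the points $\eta$ such that $\alpha(v,\eta)\notin\cA_v$
for some $v$. By continuity it suffices to test a countable dense set of vectors
$v$, so we have removed an invariant null set.

\begin{lemma}\label{lemsinv}
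$\cA$ is invariant under $H^s$.
\end{lemma}

\begin{proof}
Read in orthonormal frames, the spaces $\cA_v$ form a compact subset
$\mathcal{K}$ of a Grassmannian of $\Lambda^k(\mathbb{R}^m)^*$. We first check
that $\mathcal{K}$ lies in one orbit of $\mathrm{Gl}(m,\mathbb{R})$. The set of
$v$ such that $\cA_v$ belongs to the closure of a given orbit is a closed union
of weak unstable leaves, so it is empty or $SM$. Hence all orbits that meet
$\mathcal{K}$ have the same closure. The action is algebraic, so each orbit is
open in its closure, and these orbits coincide. Their common value is an embedded
submanifold onto which the group submerses. By compactness, two nearby points of
it, one of them in $\mathcal{K}$, differ by a matrix $\sigma$ with $|\sigma-I|$
at most a constant times their distance.

By Lemma \ref{lembundle} and compactness there is $c>0$ with the following
property. For every $u$ there are $\eta_1,\ldots,\eta_r\in\Omega$, endpoints of
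vectors in the $\rho$-ball of $W^u(u)$, such that the forms $\alpha(u,\eta_i)$
are a basis of $\cA_u$ with Gram determinant at least $c$.

The bundle $\cA$ is invariant under the flow, so it is enough to consider
$v'\in W^s(v)$. Let $T$ be large and choose the $\eta_i$ for $u=v_T$. For each
$i$ let $(v,w,v',w')$ be the quadrilateral with $w^+=\eta_i$. It satisfies the
hypothesis of Lemma \ref{lemquad} with $c_0$ independent of $T$. In fact, the
unstable sides are bounded at time $T$ and contract backward. Since the
foliations are $C^1$, $d(w_T,w'_T)=O(e^{-aT})$. So $w'$ is a translate of a
vector of $W^s(w)$ by a time $O(e^{-aT})$. As $d(w,w')$ is bounded, we get
$d(w_t,w'_t)=O(e^{-at})$ for $0\leq t\leq T$.

Let $\sigma_i$ be the holonomy of this quadrilateral at time $T$. Because $F$ is
$H^s$-invariant, $H^s_{v'_Tv_T}$ takes $\alpha(v'_T,\eta_i)$ to a multiple of
$\sigma_i\cdot\alpha(v_T,\eta_i)$. Therefore $H^s_{v'_Tv_T}\cA_{v'_T}$ is at
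distance $O(T^2e^{(b-2a)T})$ from $\cA_{v_T}$. By the first paragraph
\[
H^s_{v'_Tv_T}\cA_{v'_T}=\sigma\cdot\cA_{v_T},\qquad
|\sigma-I|=O(T^2e^{(b-2a)T}).
\]
Going back to time $0$ we get $H^s_{v'v}\cA_{v'}=\bar\sigma\cdot\cA_v$, where
$\bar\sigma=A_T(v)^{-1}\sigma A_T(v)$. By (\ref{rates}),
$|\bar\sigma-I|=O(T^2e^{(2b-3a)T})$, which tends to zero. Hence
$H^s_{v'v}\cA_{v'}=\cA_v$.
\end{proof}

\begin{lemma}\label{lemnoplane}
No $k$-plane $W\subset N_v$ is annihilated by all the forms in $\cA_v$.
\end{lemma}

\begin{proof}
Let $\mathsf{G}\subset\mathrm{Gl}(N_v)$ be the stabilizer of $\cA_v$. It is a
closed subgroup. By the last two lemmas it contains the holonomies of all
quadrilaterals based at $v$.

We claim that $\mathsf{G}$ is transitive on the hyperplanes of $N_v$. Take
$v'\in W^s(v)$ with $v'\neq v$, so that $v'^-\neq v^-$, and consider
\[
\Psi=H^s_{v'v}\circ\Phi_{v'}\circ\pi_{vv'}\circ\Phi_v^{-1}.
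\]
This is a $C^1$ map into $N_v$, defined on $N_v$ minus the point $z_0$ that
corresponds to $v'^-$. By Lemma \ref{lemchart} each differential $d\Psi(z)$ is
the holonomy of a quadrilateral, so it belongs to $\mathsf{G}$. When
$z\to\infty$ the corresponding boundary point tends to $v^-$, which is the
endpoint of a vector in $W^u(v')$. Hence $\Psi$ has a finite limit at infinity.

Let $L$ and $\ker\beta$ be two hyperplanes, where $\beta\in N_v^*$. Note that
$\dim L=m-1\geq1$. Restrict $\beta\circ\Psi$ to a translate of $L$ that misses
$z_0$. This function has a limit at infinity, so it attains a maximum or a
minimum at some point $z$. There $d\Psi(z)L=\ker\beta$, which proves the claim.

We finish with the dimension count of Kleiman's transversality theorem. Take
$\alpha=\alpha(v,\eta)\in\cA_v$. Let $\mathcal{X}$ and $\mathcal{Y}$ be the
manifolds of hyperplanes containing $W$ and $\ker\alpha$, respectively. They have
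dimensions $m-k-1$ and $k-1$. By transitivity the map $(\sigma,L)\mapsto\sigma L$
is a submersion of $\mathsf{G}\times\mathcal{X}$ onto the space of hyperplanes,
which has dimension $m-1$. The preimage of $\mathcal{Y}$ is thus a manifold of
dimension $\dim\mathsf{G}-1$, and its projection to $\mathsf{G}$ misses some
$\sigma$. No hyperplane contains both $\sigma W$ and $\ker\alpha$, so these
subspaces are complementary. Then $\sigma^{-1}\cdot\alpha\in\cA_v$ does not
vanish on $W$.
\end{proof}

\noindent\textbf{End of proof of Lemma \ref{lemmain}:} Put
\[
Z(v,W)=\{w\in\cP_-(v):H^u_{vw}W\cap F(w)\neq\{0\}\},\qquad
\theta(v)=\max_W\mu_v(Z(v,W)).
\]
As a function of $W$, the measure $\mu_v(Z(v,W))$ is the decreasing limit of the
continuous functions $\int(1-i|\alpha(v,w^+)(W)|)_+\,d\mu_v(w)$, $i\to\infty$.
So the maximum exists and $\theta$ is measurable. It is constant on the atoms of
$\cP_-$.

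The conditional measure on $\cP_{(-\infty,T]}(w)$ is $f^{-T}_*\mu_{f^Tw}$. The
map $f^T$ takes the part of $Z(v,W)$ in this atom onto
$Z(f^Tw,A_T(w)H^u_{vw}W)$. Hence for almost every $v$, every $W$ and
$\mu_v$-almost every $w$,
\begin{equation}\label{zeroone}
\mu_v\left(Z(v,W)\,\middle|\,\cP_{(-\infty,T]}\right)(w)\leq\theta(f^Tw).
\end{equation}
For $T=1$ this gives $\theta\leq\mathbb{E}[\theta\circ f|\cP_-]$. Both sides have
the same integral, so they are equal. Since $\theta$ and $\theta\circ f$ have the
same $L^2$ norm, it follows that $\theta\circ f=\theta$ almost everywhere. So the
right-hand side of (\ref{zeroone}) is $\theta(v)$. By Lemma \ref{lempart} and the
martingale theorem, the left-hand side tends to the indicator function of
$Z(v,W)$. Therefore $\theta(v)$ is $0$ or $1$.

Suppose $\theta(v)=1$. Then some $W$ is annihilated by $\alpha(v,w^+)$ for almost
all $w$ in an open subset of $W^u(v)$. By Lemma \ref{lembundle} it is annihilated
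by $\cA_v$, contradicting Lemma \ref{lemnoplane}. Hence $\theta=0$ almost
everywhere.\hfill$\square$

\section{Continuity of the Lyapunov spectrum}\label{seccont}

\begin{theorem}\label{main}
Let $M_j$ and $M$ be closed connected smooth Riemannian $n$-manifolds with
sectional curvatures in $[-b^2,-a^2]$, where $0<a\leq b$. Suppose that $M_j\to M$
in the Gromov--Hausdorff topology. Then
\begin{enumerate}
\item the Liouville entropy of $M_j$ converges to that of $M$;
\item if $2b<3a$, then $\lambda_k(M_j)\to\lambda_k(M)$ for every
$k=1,\ldots,n-1$.
\end{enumerate}
\end{theorem}

We first reduce the theorem to the setting of Section \ref{secaver}. It is enough
to show that any subsequence has a further subsequence satisfying the conclusion.
The diameters are bounded, and by the Margulis lemma the volumes are bounded
below. By the Cheeger--Gromov compactness theorem \cite{GW,Pe}, a subsequence
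converges in the $C^1$ topology, after pulling back by diffeomorphisms, to a
$C^{1,\alpha}$ metric. The limit is isometric to $M$, and the isometry is $C^2$
by \cite{CH}. Approximating the resulting diffeomorphisms $M\to M_j$ by smooth
ones, we get metrics $g_j\to g$ in $\cR(a,b)$ as in Section \ref{secaver}. The
first statement is now Proposition \ref{propconv}.

From here on let $2b<3a$. Formula (\ref{Lk}) bounds $L_k$ from above by
finite-time quantities. To bound it from below, put for an integer $T\geq1$
\[
\Gamma_T(v,w,W)=\log\Jac\left(A_T(w)|_{H^u_{vw}W}\right),\qquad
c_T(v)=\min_W\int\Gamma_T(v,w,W)\,d\mu_v(w),
\]
where $W$ runs through the $k$-planes of $N_v$. By (\ref{rates}),
$0\leq\Gamma_T\leq kbT$. Write $\bar c_T(g)=\int c_T\,d\mu$, and likewise for
$g_j$.

\begin{lemma}\label{lemlower}
We have $\bar c_T\leq TL_k$, both for $g$ and for $g_j$. If
$\lambda_k(g)>\lambda_{k+1}(g)$ then $\bar c_T(g)/T\to L_k(g)$.
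\end{lemma}

\begin{proof}
The planes $A_T(w)H^u_{vw}W$, $w\in\cP_-(v)$, are carried to one another by
unstable holonomies. Integrating first over the atoms of $\cP_{(-\infty,T]}$ we
get $c_{T+T'}(v)\geq c_T(v)+\int c_{T'}\circ f^T\,d\mu_v$. So $\bar c_T$ is
superadditive. Since $\bar c_T\leq\int\log\|\Lambda^kA_T\|\,d\mu$, the first
claim follows.

For the second, take $v$ as in Lemma \ref{lemmain}, with $\mu_v$-almost every $w$
regular in the sense of Oseledets. Let $W_T$ attain the minimum in $c_T(v)$.
Choose a sequence of times along which $c_T(v)/T$ tends to its lower limit and
$W_T\to W$. For $\mu_v$-almost every $w$ the plane $H^u_{vw}W$ is transversal to
$F(w)$. By the Multiplicative Ergodic Theorem, $F(w)$ is the limit of the span of
the $m-k$ least expanded singular directions of $A_T(w)$. Hence
$\Gamma_T(v,w,W_T)-\log\|\Lambda^kA_T(w)\|$ stays bounded along the sequence, and
$\Gamma_T(v,w,W_T)/T\to L_k$. By dominated convergence $\liminf c_T(v)/T=L_k$.
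Fatou's lemma concludes the proof.
\end{proof}

\begin{lemma}\label{lemcT}
For fixed $T$ we have $\bar c_T(g_j)\to\bar c_T(g)$.
\end{lemma}

\begin{proof}
Let $\nu^j=\int\delta_v\otimes\mu^j_v\,d\mu^j(v)$, and define $\nu$ likewise.
These measures are symmetric, and by Lemma \ref{lempart} they satisfy the
hypothesis of Corollary \ref{corhol}.

Fix $l$ and consider the compact set of pairs $(v,w)$ with
$d(f^{-l}v,f^{-l}w)\leq2\operatorname{diam}\cP$. It carries $\nu$, and also
$\nu^j$ for large $j$. As $\cP$ is fine, on this set the formula for
$H^{u,l}_{vw}$ of the metric $g$ defines a continuous family of isomorphisms. Let
$\Gamma_{T,l}$ be the function obtained from $\Gamma_T$ by using $H^{u,l}$ in
place of $H^u$. Extend it continuously to all triples $(v,w,W)$, with values in
$[0,kbT]$. We claim that
\begin{equation}\label{approx}
\lim_{l\to\infty}\limsup_{j\to\infty}
\int\sup_W|\Gamma^j_T-\Gamma_{T,l}|\,d\nu^j=0 .
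\end{equation}
In fact, by Corollary \ref{corhol} the holonomy of $g_j$ is close in $L^1(\nu^j)$
to its $l$-th approximation, uniformly in $j$. The case $l=0$ and the symmetry of
$\nu^j$ show that this holonomy and its inverse are bounded in $L^1(\nu^j)$. For
fixed $l$, Proposition \ref{propconv} shows that the difference between the
$l$-th approximations for $g_j$ and $g$ tends to zero in $\nu^j$-probability, and
so does $A^j_T(w)-A_T(w)$. The integrand in (\ref{approx}) is bounded, so the
claim follows. The same argument gives
$\int\sup_W|\Gamma_T-\Gamma_{T,l}|\,d\nu\to0$.

For fixed $l$, the functions $\Gamma_{T,l}(v,\cdot,W)$ form a compact subset of
$C(SM)$. Applying Proposition \ref{propcond} to finite nets in this set we get
\[
\int\min_W\int\Gamma_{T,l}\,d\mu^j_v\,d\mu^j(v)\longrightarrow
\int\min_W\int\Gamma_{T,l}\,d\mu_v\,d\mu(v).
\]
Letting $l\to\infty$ proves the lemma.
\end{proof}

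\noindent\textbf{End of proof of Theorem \ref{main}:} By (\ref{Lk}) and
Proposition \ref{propconv}, $\limsup_jL_k(g_j)\leq L_k(g)$ for every $k$. It
remains to prove
\begin{equation}\label{lsc}
\liminf_jL_k(g_j)\geq L_k(g).
\end{equation}
This holds for $k=0$, where $L_0=0$, and for $k=m$ by the first statement. If
$\lambda_k(g)>\lambda_{k+1}(g)$, the last two lemmas give
$\liminf_jL_k(g_j)\geq\bar c_T(g)/T$, and (\ref{lsc}) follows as $T\to\infty$.

For the other indices we use concavity, as in the continuity theorem of
\cite{AS}. Between two consecutive indices already treated, $k\mapsto L_k(g)$ is
affine, while $k\mapsto L_k(g_j)$ is concave. So (\ref{lsc}) holds for all
$k$.\hfill$\square$

\section{Morse and Oseledets decompositions of generic metrics}\label{secgeneric}

Let $n\geq3$. Denote by $\cR^2$ the set of $C^2$ metrics on $M$ whose sectional
curvatures are negative and satisfy $\max|K|<\frac94\min|K|$, with the $C^2$
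topology. It is an open subset of a Banach space, and the smooth metrics are
dense in it. It is not empty if $M$ is hyperbolic.

For $g\in\cR^2$ the geodesic flow is a $C^1$ Anosov flow. The operators $U$ and
$A_t$ are defined as before and depend continuously on $g$. We define $L_k$ and
$\lambda_k$ by (\ref{Lk}), so that $\lambda_k$ is the integral of the $k$-th
exponent and $L_k$ is upper semicontinuous. When $\mu$ is ergodic, the Oseledets
and Morse decompositions of $A$ coincide exactly when the Oseledets splitting of
$E^u$ is trivial or dominated (see \cite{AS}).

We use two results on smooth strictly $1/4$-pinched negatively curved metrics in
dimension $n\geq3$.

\begin{enumerate}
\item[(a)] If $\lambda_1=\lambda_m$ then the curvature is constant (Butler
\cite{Bu}).
\item[(b)] The metrics with $\lambda_1>\cdots>\lambda_m$ are dense (Mitsutani
\cite{Mi}, Theorem 1.1).
\end{enumerate}

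\begin{theorem}\label{generic}
\begin{enumerate}
\item The map $g\in\cR^2\mapsto(\lambda_1,\ldots,\lambda_m)$ is continuous at
every smooth metric.
\item On an open and dense subset of $\cR^2$ we have
$\lambda_1>\cdots>\lambda_m$. For generic $g\in\cR^2$ the Liouville measure is
ergodic and has simple spectrum.
\item Let $\mathcal{U}=\cR^2$ if $n$ is odd. If $n$ is even, let $\mathcal{U}$ be
a sufficiently small neighborhood of a metric of constant curvature. Then for
generic $g\in\mathcal{U}$ the Oseledets splitting is neither trivial nor
dominated along almost every orbit. So the Oseledets and Morse decompositions are
different.
\item If $n$ is odd and $g\in\cR^2$ is smooth, the two decompositions coincide if
and only if $g$ has constant curvature.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $g$ be smooth and $\varepsilon>0$. The metrics near $g$ satisfy common
curvature bounds with $2b<3a$. By Theorem \ref{main} there is an open
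neighborhood of $g$ in which all smooth metrics have
$L_k\geq L_k(g)-\varepsilon$. By upper semicontinuity this inequality defines a
closed set, so it holds on the whole neighborhood. This proves (1).

The first part of (2) follows from (1) and (b). For the second, identify all unit
tangent bundles by rescaling. The Liouville measure is ergodic if and only if
\[
\inf_{T\geq1}\left\|\frac1T\int_0^T\psi\circ\phi_t\,dt-\int\psi\,d\mu\right\|_{L^2(\mu)}=0
\]
for all $\psi$ in a countable dense subset of $C(SM)$. Each of these norms is
continuous in $g$. Hence the ergodic metrics form a $G_\delta$ set, which is
dense because it contains the smooth metrics.

For generic $g$ almost every orbit is therefore dense and has simple spectrum. A
dominated splitting along a dense orbit extends continuously to $SM$. So for (3)
it is enough to check that, for $g\in\mathcal{U}$, the bundle $E^u\simeq N$ is
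not a sum of continuous invariant line bundles.

Let $n$ be odd. The restriction of $N$ to a fiber of $SM\to M$ is the tangent
bundle of an even-dimensional sphere. Its Euler class is not zero, so it has no
proper nonzero subbundle. Thus $E^u$ has no dominated splitting at all, which
gives (3). It also shows that the decompositions coincide exactly when
$\lambda_1=\lambda_m$, and (4) follows from (a).

Now let $n$ be even and let $g_0$ have constant curvature. Its frame flow is
topologically transitive on each component of the frame bundle, by Moore's
ergodicity theorem. So some frame returns close to its own rotation by a right
angle in a normal $2$-plane. By the closing lemma there is a closed geodesic
whose return map on $E^u$ has a nonreal eigenvalue. This closed geodesic and this
property persist for the metrics $C^2$-close to $g_0$. For them $E^u$ is not a
sum of invariant line bundles, concluding the proof.
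\end{proof}

\end{document}
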